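\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,theorem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbf{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Wf}{W^{\mathrm{far}}}
\newcommand{\Wn}{W^{\mathrm{near}}}
\newcommand{\Gf}{G^{\mathrm{far}}}
\newcommand{\pf}{\noindent\emph{Proof:} }
\newcommand{\eop}{$\Box$\medskip}

\begin{document}
\title{Global well-posedness and scattering for the defocusing, quintic nonlinear Schr\"odinger equation when $d=2$ and $u_0\in\dot H^{1/2}$ is radial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} We prove that every radial datum in the scale invariant space $\dot H^{1/2}(\R^2)$ generates a global, scattering solution of the defocusing quintic Schr\"odinger equation. The scattering size is bounded by a function of the norm of the datum. We assume no a priori bound on the critical norm, no finite mass, and no additional regularity or decay. The main new tool is a long time estimate on intervals whose length is exponentially large in the frequency. It is combined with an almost conservation law for the pseudoconformal energy.

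\section{Introduction}
The subject of this paper is the initial value problem
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=F(u)=|u|^4u,\qquad u(0)=u_0\in\dot H^{1/2}(\R^2),
\end{equation}
with $u_0$ radial. The symmetry
\begin{equation}\label{scale}
u(t,x)\mapsto\lambda^{1/2}u(\lambda^2t,\lambda x)
\end{equation}
preserves the $\dot H^{1/2}$ norm of the datum. It also preserves the scattering size
\[
\|u\|_{S(I)}=\|u\|_{L^{12}_tL^6_x(I\times\R^2)}.
\]

\begin{definition}[Solution]
A solution on an interval $I$ is a function $u\in C(I;\dot H^{1/2})$ which lies in $S(J)$ for each compact $J\subset I$ and obeys Duhamel's formula.
\end{definition}

\begin{definition}[Scattering]
A global solution scatters if $e^{-it\Delta}u(t)$ converges in $\dot H^{1/2}$ as $t\to+\infty$ and as $t\to-\infty$.
\end{definition}

\begin{theorem}\label{local}
Each $u_0\in\dot H^{1/2}$ has a unique maximal solution, which depends continuously on $u_0$ on compact subintervals of its lifespan $I$. If $\|u\|_{S(I)}<\infty$, then $I=\R$, $u$ scatters, and $\|u\|_{L^\infty_t\dot H^{1/2}}+\|u\|_{L^8_{t,x}}$ is bounded in terms of $\|u\|_{S(I)}$ and $\|u_0\|_{\dot H^{1/2}}$. Small data satisfy $\|u\|_{S(\R)}\lesssim\|u_0\|_{\dot H^{1/2}}$. Every free wave in $\dot H^{1/2}$ is the asymptotic state of a solution defined near $t=+\infty$, and of one defined near $t=-\infty$. Schwartz data give global Schwartz solutions.
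\end{theorem}

\pf This is the standard theory; see \cite{CW1}, \cite{CW2}. It rests on Strichartz estimates, on the bound $\||\nabla|^{1/2}F(u)\|_{L^{3/2}_tL^{6/5}_x}\lesssim\|u\|_S^4\||\nabla|^{1/2}u\|_{L^3_tL^6_x}$, and on
\begin{equation}\label{kato}
\Big\|\int_{t_0}^te^{i(t-s)\Delta}G(s)\,ds\Big\|_S\lesssim\|G\|_{L^{12/5}_tL^{6/5}_x},
\end{equation}
which follows from the dispersive and Hardy--Littlewood--Sobolev inequalities. \eop

It is conjectured that a defocusing Schr\"odinger equation between the mass critical and energy critical powers scatters for all data in its critical Sobolev space; see for example \cite{SZ}. The difficulty is that no conservation law controls the critical norm. The known results for (\ref{nls}) avoid this difficulty in one of two ways.

\begin{itemize}
\item \emph{Subcritical data of finite mass.} Scattering in $H^s(\R^2)$ was proved by Nakanishi \cite{N} for $s=1$, by Colliander, Grillakis and Tzirakis \cite{CGT} for $s>\frac45$, and by Dodson \cite{D2} for $s>\frac12$ and radial data. Recently Wang \cite{W} removed the symmetry assumption for $s>\frac12$. Su and Zhao \cite{SZ} did the same for the cubic equation on $\R^3$. The endpoint is excluded in all these works.
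\item \emph{A priori bounds.} Yu \cite{Y} proved that a solution of (\ref{nls}) scatters if it stays bounded in $\dot H^{1/2}$ on its lifespan. This is the planar counterpart of a theorem of Kenig and Merle \cite{KM}.
\end{itemize}

\noindent\textbf{Remark:} There are also results for the cubic equation on $\R^3$ with critical data that satisfy an additional condition modelled on $L^1$; see \cite{D3}, \cite{SW}.\medskip

We prove the conjecture for (\ref{nls}) with radial data.

\begin{theorem}\label{main}
For every radial $u_0\in\dot H^{1/2}(\R^2)$ the solution of (\ref{nls}) is global and scatters. Moreover, there is a function $\mathcal C:[0,\infty)\to[0,\infty)$ such that
\begin{equation}\label{uniform}
\|u\|_{L^\infty_t\dot H^{1/2}_x(\R\times\R^2)}+\|u\|_{L^8_{t,x}(\R\times\R^2)}\le\mathcal C(\|u_0\|_{\dot H^{1/2}}).
\end{equation}
\end{theorem}

This follows from an explicit bound. Write $\|v\|_\Sigma=\|v\|_{H^1}+\|xv\|_{L^2}$.

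\begin{theorem}\label{quant}
There are absolute constants $\epsilon>0$ and $C$ with the following property. If $u_0=v_0+g$, where $v_0\in\Sigma$ and $g$ are radial and $\|g\|_{\dot H^{1/2}}\le\epsilon$, then $u$ is global and
\[
\|u\|_{S(\R)}\le C(1+\|v_0\|_\Sigma)^C.
\]
\end{theorem}

\noindent\textbf{Remark:} Radial symmetry and the quintic power are both used in an essential way. We make no claim about nonradial data or other powers.

\subsection{Method of proof}
The small function $g$ in Theorem \ref{quant} may have infinite energy and infinite mass. These cause separate problems.

The first problem is at high frequency. The Fourier truncation method \cite{B} and the I-method \cite{CKSTT} track the energy below a frequency $N$. When $s>\frac12$, the natural frequency associated with this energy is smaller than $N$ by a power of $N$. This leaves room for the induction on frequency in the long time Strichartz estimates of \cite{D1}, \cite{D2}. When $s=\frac12$, the pigeonhole principle provides only a factor $\log N$, while the time interval still has length a power of $N$.

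We therefore prove that a solution of small energy which lives for a time $T$ radiates very little at frequencies above $(\log T)^{50/51}$. To do this we split the solution into a part which is Gevrey regular in time, uniformly on all time windows, and a part with finite global smoothing norm. Working with frequency in time, rather than in space, doubles the Gevrey exponent. This is what brings the power of $\log T$ below one.

The second problem is at low frequency. Without finite mass the interaction Morawetz estimate is not available. We use instead the pseudoconformal energy of $u$ minus a small free wave, as in \cite{D3}. Here this energy is infinite and must be truncated. The part of the free wave far from the origin is harmless because there the radial quintic equation behaves like the one dimensional mass critical equation with small mass. We obtain a quantity which decreases by a fixed factor, in self-similar variables, each time $t$ is multiplied by a large constant.

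The overall plan of splitting off a small critical piece, and recovering a uniform bound from a profile decomposition, follows Dodson's work \cite{D4} on the radial cubic wave equation. Our smoothing norms are time localized variants of those of Agmon and H\"ormander \cite{AH}. Gevrey weights for polynomial nonlinearities go back to Foias and Temam \cite{FT}. A qualitative splitting of radial solutions into radiation and a smooth part appears in Tao \cite{T2}.

Section 2 contains the linear estimates. In \S3 we reduce Theorems \ref{main} and \ref{quant} to an estimate on one time step. In \S4 we prove the long time estimate. In \S5 we treat the region away from the origin, and in \S6 we bound the energy increment.

All functions are radial in $x$. We write $r=|x|$, $\|\cdot\|_p$ for the $L^p(\R^2)$ norm, and $\cL=i\partial_t+\Delta$. Also $F'(Z)Y=3|Z|^4Y+2|Z|^2Z^2\bar Y$. The notation $A\lesssim_BD$ means $A\le C(B)D$. Complex conjugates are omitted in products when they play no role.

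\section{Linear estimates}
\subsection{Sobolev spaces}
Fix a smooth radial $\psi$ with $0\le\psi\le1$, equal to $1$ on $|\xi|\le1$ and to $0$ on $|\xi|\ge2$. Let $P_{\le K}$ have symbol $\psi(\xi/K)$, and let $P_{>K}=1-P_{\le K}$ and $P_K=P_{\le K}-P_{\le K/2}$. Sums over frequencies and radii are dyadic. We use $\dot H^{1/2}\subset L^4$ and
\begin{equation}\label{rad}
r|g|^2\lesssim\|g\|_2\|\nabla g\|_2,\qquad r|g|^4\lesssim\|g\|_6^3\|\nabla g\|_2,\qquad\|g\|_6^6\lesssim\|g\|_4^4\|\nabla g\|_2^2 .
\end{equation}
If $\|\nabla g\|_2+\|g\|_6\le\delta$, then
\begin{equation}\label{rad2}
|g|\lesssim\delta\min(r^{-1/8},r^{-1/4}),\qquad\|g\|_p\lesssim_p\delta\quad(6\le p<\infty).
\end{equation}
For $r\le1$ the pointwise bound follows from $|g(r)-g(1)|\lesssim\delta|\log r|^{1/2}$. Finally, for $2\le p\le\infty$,
\begin{equation}\label{besov}
\|g\|_{\dot B^{1/2}_{p,2}}^2=\sum_KK\|P_Kg\|_p^2\sim\int\|g(\cdot+y)-g\|_p^2\,|y|^{-3}dy .
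\end{equation}

\subsection{Strichartz estimates}
On radial functions,
\begin{equation}\label{bessel}
\begin{aligned}
e^{it\Delta}g(r)&=\frac1{2it}\int_0^\infty e^{i(r^2+r'^2)/4t}J_0\Big(\frac{rr'}{2t}\Big)g(r')\,r'dr'\\
&=\frac12\int_0^\infty e^{-it\omega}J_0(\sqrt\omega\,r)\hat g(\sqrt\omega)\,d\omega .
\end{aligned}
\end{equation}

\begin{theorem}\label{str}
Let $w=e^{it\Delta}g$ with $g$ radial. If $p,q<\infty$ and $\frac1p+\frac1q\le\frac12$, then $\|w\|_{L^p_tL^q_x}\lesssim\|g\|_{\dot H^{1-2/p-2/q}}$. Also,
\begin{align}
\|w\|_{L^2_tL^\infty_x}+\|r^{1/2}w\|_{L^4_tL^\infty_x}&\lesssim\|g\|_2,\label{s0}\\
\|w\|_{L^4_tL^\infty_x}+\|w\|_{L^2_t\dot B^{1/2}_{\infty,2}}+\sup_rr^{1/2}\|\nabla w(\cdot,r)\|_{L^2_t}&\lesssim\|g\|_{\dot H^{1/2}},\label{s1}\\
\|r^{1/2}w\|_{L^6_tL^\infty_x}&\lesssim\|g\|_{H^{1/2}}.\label{s2}
\end{align}
\end{theorem}

\pf The first claim is the usual Strichartz estimate with Sobolev embedding. The two bounds in (\ref{s0}) are in \cite{T1} and \cite{KTV} respectively. The $L^4_tL^\infty_x$ bound follows by $TT^*$, since the kernel of $|\nabla|^{-1}e^{it\Delta}$ is $O(|t|^{-1/2})$. The Besov bound is (\ref{s0}) for each $P_Kg$. The last bound in (\ref{s1}) follows from Plancherel's theorem in (\ref{bessel}) and $|J_0'(x)|\lesssim x^{-1/2}$. For (\ref{s2}), interpolate (\ref{s0}) with (\ref{rad}) at each dyadic frequency. \eop

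For $J=[t_0,t_1]$ put
\[
\|Y\|_{\cD^\sigma(J)}=\|Y(t_0)\|_{\dot H^\sigma}+\|\cL Y\|_{L^1(J;\dot H^\sigma)}.
\]
By Duhamel's formula, $1_JY$ is a superposition of waves $1_{t>s}e^{it\Delta}g_s$ whose $\dot H^\sigma$ norms have total at most $2\|Y\|_{\cD^\sigma}$. So Theorem \ref{str} applies to $Y$, with $\cD^\sigma$ in place of $\dot H^\sigma$.

\subsection{Local smoothing spaces}
Let $A_1=\{r<2\}$, and $A_R=\{R\le r<2R\}$ for dyadic $R\ge2$. Let $\mathcal I_R$ be the dyadic time intervals of length $R$, with $\mathcal I_\infty=\{\R\}$. Put $\varpi(r)=r^{1/5}+r^{1/2}$.

\begin{definition}[Smoothing norms]
For $I\in\mathcal I_R$ let
\[
[g]_{R,I}=\sup_{r\in A_R}\varpi(r)\|g(\cdot,r)\|_{L^2(I)},\qquad
[G]^*_{R,I}=\int_{A_R}r^{1/2}\|G(\cdot,r)\|_{L^2(I)}\,dr .
\]
For $\ell\ge R$ dyadic or infinite, let
\[
\|g\|_{R,\ell}=\sup_{J\in\mathcal I_\ell}\Big(\sum_{I\in\mathcal I_R,\ I\subset J}[g]_{R,I}^2\Big)^{1/2}.
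\]
For $\ell<R$ let $\|g\|_{R,\ell}=\|g\|_{R,R}$. Define $\|G\|^*_{R,\ell}$ in the same way from $[G]^*_{R,I}$. Finally,
\[
\|g\|_X=\sup_R\|g\|_{R,\infty},\qquad\|G\|_{X^*}=\sum_R\|G\|^*_{R,\infty},\qquad
\|G\|_{\cN}=\|G\|_{L^1_t(\dot H^1\cap L^6)}+\|G\|_{L^2_{t,x}} .
\]
\end{definition}

Note that $\|g\|_X\le\|\varpi g\|_{L^2_tL^\infty_x}\lesssim\|g\|_{L^2_tH^1_x}$. Potentials are measured by
\[
\|\mathcal V\|_{\cP}=\sup_R\ \sup_{I\in\mathcal I_R}R^{1/4}\int_{A_R}\sup_{t\in I}|\mathcal V(t,r)|\,dr ,
\]
so that
\begin{equation}\label{pot}
\|\mathcal Vg\|_{X^*}\le\|\mathcal V\|_{\cP}\sum_RR^{-1/4}\|g\|_{R,\infty}\lesssim\|\mathcal V\|_{\cP}\|g\|_X .
\end{equation}

Let $m(D_t)$ be the operator that multiplies $e^{-it\omega}$ by $m(\omega)$. Put $\Pi_{\le\Omega}=\psi(D_t/\Omega)$ and $\Pi_{>\Omega}=1-\Pi_{\le\Omega}$. We say that $m$ has \emph{size $a$ at scale $R$} if $|m^{(j)}|\lesssim aR^j$ for $j=0,1,2$.

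\begin{lemma}\label{mult}
If $m$ has size $a$ at scale $R$, and $I,I'$ are intervals of length $\sim R$, then
\[
\|1_Im(D_t)1_{I'}\|_{L^2\to L^2}\lesssim a(1+\mathrm{dist}(I,I')/R)^{-2}.
\]
In particular, multipliers of size $1$ at scale $1$ are bounded in the norms $\|\cdot\|_{R,\ell}$ and $\|\cdot\|^*_{R,\ell}$.
\end{lemma}

\pf If $\mathrm{dist}(I,I')\lesssim R$, use Plancherel's theorem. Otherwise the kernel is $-(t-t')^{-2}$ times the kernel of $m''(D_t)$. Expand $(t-t')^{-2}$ in a power series about the centers of $I$ and $I'$, and apply Plancherel's theorem to each term. \eop

Write $\cR G=-i\int_{-\infty}^te^{i(t-s)\Delta}G(s)\,ds$.

\begin{lemma}\label{res}
Let $m$ have size $1$ at scale $1$ and be supported in $|\omega|\ge\Omega\ge1$. For $R\le\ell\le\infty$,
\[
\|m(D_t)\cR G\|_{R,\ell}\lesssim\Omega^{-7/20}\sum_{R'}\|G\|^*_{R',\ell}.
\]
\end{lemma}

\pf At time frequency $\omega$, $\cR$ is the resolvent $(\omega+i0+\Delta)^{-1}$. Put $\kappa=|\omega|^{1/2}$, $r_<=\min(r,r')$ and $r_>=\max(r,r')$. Its kernel with respect to $r'dr'$ is a constant times
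\[
J_0(\kappa r_<)H_0^{(1)}(\kappa r_>)\quad(\omega>0),\qquad I_0(\kappa r_<)K_0(\kappa r_>)\quad(\omega<0).
\]
For $|\omega|\gtrsim1$, the functions $J_0(\kappa r)$ and $H^{(1)}_0(\kappa r)$ of $\omega$ have, at scale $1+r$, the size
\begin{equation}\label{size}
\min\big((\kappa r)^{-1/5},(\kappa r)^{-1/2}\big)\lesssim\min\big(|\omega|^{-1/4}r^{-1/2},\ |\omega|^{-1/10}\varpi(r)^{-1}\big).
\end{equation}
The same is true of $e^{-\kappa r}I_0(\kappa r)$ and $e^{\kappa r}K_0(\kappa r)$.

We may assume that $G$ is supported in one shell $A_{R'}$. If $R/2\le R'\le2R$, then $m$ times the kernel has size $\Omega^{-7/20}\varpi(r)^{-1}r'^{-1/2}$ at scale $R$. The claim follows from Lemma \ref{mult}, Minkowski's inequality in $r'$, and Young's inequality for the sum over intervals.

Otherwise $m$ times the kernel is a product $k_1(\omega,r)k_2(\omega,r')$. Here $k_1$ has size $\Omega^{-1/10}\varpi(r)^{-1}$ at scale $R$, and $k_2$ has size $\Omega^{-1/4}r'^{-1/2}$ at scale $R'$. For $\omega<0$ this is seen by multiplying $I_0$ by $e^{-\kappa r_*}$ and $K_0$ by $e^{\kappa r_*}$, where $r_*=\frac34\max(R,R')$. Define the function of time $\gamma=\int k_2(D_t,r')G(\cdot,r')\,r'dr'$. Lemma \ref{mult}, at scale $R'$ and then at scale $R$, gives
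\[
\sup_{J\in\mathcal I_\ell}\|\gamma\|_{L^2(J)}\lesssim\Omega^{-1/4}\|G\|^*_{R',\ell},\qquad
\|k_1(D_t,r)\gamma\|_{R,\ell}\lesssim\Omega^{-1/10}\sup_{J\in\mathcal I_\ell}\|\gamma\|_{L^2(J)}.\quad\Box
\]

\begin{lemma}\label{free}
Let $K,\Omega\ge1$ and let $J$ be an interval. Then
\begin{align}
\Big\|\int_Je^{-is\Delta}P_KG(s)\,ds\Big\|_2&\lesssim K^{-1/2}\|G\|_{X^*},\label{dual}\\
\|\Pi_{>\Omega}\cR G\|_X&\lesssim\Omega^{-3/5}\|G\|_{\cN}.\label{force}
\end{align}
If $\hat Y$ is supported in $|\xi|\ge1$ and $\|Y\|_{\cD^{1/2}(J)}\le1$, then
\begin{equation}\label{Ybound}
\|1_JY\|_X\lesssim1,\qquad\|\Pi_{>\Omega}(1_JY)\|_X\lesssim\Omega^{-7/20}.
\end{equation}
\end{lemma}

\pf Suppose $\hat g$ is supported in $|\xi|\gtrsim K\gtrsim1$. By (\ref{bessel}), $e^{it\Delta}g=J_0(\sqrt{D_t}\,r)\gamma$, where $\|\gamma\|_{L^2_t}\sim\|g\|_2$ and $\gamma$ has frequencies $\omega\gtrsim K^2$. Lemma \ref{mult} and (\ref{size}) give
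\begin{equation}\label{hom}
\|e^{it\Delta}g\|_X\lesssim K^{-1/5}\|g\|_2 .
\end{equation}
They give the constant $K^{-1/2}$ if $\varpi$ is replaced by $r^{1/2}$, and (\ref{dual}) is the dual of that bound. Sharp cutoffs in time do not increase the $X$ norm, so the first bound in (\ref{Ybound}) follows too.

Now let $K=\Omega^{1/2}/10$. By (\ref{hom}), spatial frequencies above $K$ contribute $K^{-6/5}$ to (\ref{force}) and $K^{-7/10}$ to (\ref{Ybound}). For lower frequencies use
\[
\|\varpi P_{\le K}g\|_\infty\lesssim K^{4/5}\|g\|_2,
\]
which follows from Bernstein's inequality and (\ref{rad}). There $|\omega-|\xi|^2|\sim|\omega|\ge\Omega$, so the contribution to (\ref{force}) is at most $K^{4/5}\Omega^{-1}\|G\|_{L^2_{t,x}}$. For (\ref{Ybound}) and $1\le K'\lesssim K$, Plancherel's theorem gives
\[
\|\Pi_{>\Omega}1_{t>s}e^{it\Delta}P_{K'}g\|_{L^2_{t,x}}\lesssim\Omega^{-1/2}\|P_{K'}g\|_2 .
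\]
So these frequencies contribute $\Omega^{-1/2}\sum_{K'\lesssim K}K'^{3/10}\lesssim\Omega^{-7/20}$. \eop

\section{The modified pseudoconformal energy and outline of the proof}
For $t>0$ write
\begin{equation}\label{pc}
u(t,x)=t^{-1}e^{i|x|^2/4t}\,U(-1/t,x/t).
\end{equation}
With $\tau=-1/t$, equation (\ref{nls}) becomes
\[
\cL U=c(\tau)F(U),\qquad c(\tau)=\tau^2 .
\]
The coefficient $c$ is decreasing on $\tau<0$. A change of variables shows that $\|u\|_{S([1,t_1])}\le\|U\|_{S([-1,-1/t_1])}$. A free wave $e^{it\Delta}f$ is transformed into
\[
W=e^{i\tau\Delta}W_0,\qquad W_0(x)=(2i)^{-1}\hat f(x/2),\qquad\|r^{1/2}W_0\|_2\sim\|f\|_{\dot H^{1/2}} .
\]
We write $V=U-W$.

The constants are chosen in the following order: $\Gamma$ is a large power of $4$, then $\eta>0$ is small, and then $\epsilon>0$ is small and $\Lambda_0$ is large.

\begin{definition}[Modified energy]
Fix a dyadic $\Lambda\ge\Lambda_0$. For $h\in\{1,16,16^2,\dots\}$ put $N=\Lambda h$ and $m_h(\xi)^2=\min(|\xi|^2,N^2+h|\xi|)$, and let
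\[
\cE_h(V)=\|m_h(D)V\|_2^2+\|P_{\le N}V\|_6^6+h^{3/4}\|V\|_2^2 .
\]
\end{definition}

The next quantity measures the part of the free wave which passes near the origin with frequency close to $N$:
\[
\alpha_\rho(f)=\rho^{1/2}\big\|P_\rho\big[(1-\psi(16\Gamma x/\rho))W_0\big]\big\|_2,\qquad
\Xi(f,N)=\sum_\rho\min\Big(\frac\rho N,\frac N\rho\Big)\alpha_\rho(f)^2 .
\]
Let $u_j$ and $f_j$ be the rescalings (\ref{scale}) of $u$ and $f$ with $\lambda=\Gamma^{j/2}$, and let $V_j$ correspond to $(u_j,f_j)$. Then
\begin{equation}\label{resc}
V_{j+1}(-1,x)=\Gamma^{-3/4}V_j(-1/\Gamma,\Gamma^{-1/2}x).
\end{equation}

\begin{lemma}\label{sum}
$\sum_{j\ge0}\sum_\rho\alpha_\rho(f_j)^2\lesssim_\Gamma\|f\|_{\dot H^{1/2}}^2$.
\end{lemma}

\pf Let $\nu(K,\rho)=K^{1/2}\|P_\rho[(\psi(x/K)-\psi(2x/K))W_0]\|_2$. Then $\sum_{K,\rho}\nu^2\lesssim\|f\|^2_{\dot H^{1/2}}$. By scaling and the triangle inequality,
\[
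\alpha_{\Gamma^{-j/2}\rho}(f_j)\le\sum_{K:\ 16\Gamma^{j+1}K>\rho}\Big(\frac\rho{\Gamma^jK}\Big)^{1/2}\nu(K,\rho).
\]
Apply Cauchy--Schwarz in $K$, and sum the resulting geometric series in $j$. \eop

Sections 4--6 are devoted to the following result.

\begin{theorem}[One time step]\label{step}
Let $u$ be a radial Schwartz solution, and let $f$ be a radial Schwartz function with $\|f\|_{\dot H^{1/2}}\le\epsilon$. Suppose that $16\le h\le16^{2\Lambda}$ and
\[
\cE_h(V(-1))\le\eta h,\qquad\Xi(f,\Lambda h)\le\epsilon/\Lambda .
\]
Then $\|u\|_{S([1,\Gamma])}\lesssim_\Gamma h^{1/6}$ and $\cE_{h/16}(V_1(-1))\le\eta h/16$.
\end{theorem}

\noindent\emph{Proof of Theorem \ref{quant}:} By approximation and Theorem \ref{local}, we may assume that $v_0$ and $g$ are Schwartz. By time translation and time reversal, it suffices to bound $\|u\|_{S([1,\infty))}$ when $u(1)=v_0+g$. Take $f=e^{-i\Delta}g$. Then $V(-1)=e^{-i|x|^2/4}v_0$, so
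\[
\cE_h(V(-1))\lesssim h^{3/4}(1+\|v_0\|_\Sigma)^6 .
\]
Choose a dyadic $\Lambda\ge\Lambda_0$, with $16^\Lambda\lesssim(1+\|v_0\|_\Sigma)^C$, such that $\cE_h(V(-1))\le\eta h$ for all $h\ge16^\Lambda$. By Lemma \ref{sum},
\[
\sum_{i=\Lambda}^{2\Lambda-1}\ \sum_{j=0}^{i}\Xi(f_j,\Lambda16^{i-j})\lesssim_\Gamma\epsilon^2 .
\]
So for one value of $i$ the inner sum is at most $\epsilon/\Lambda$. Apply Theorem \ref{step} successively to $(u_j,f_j)$ with $h=16^{i-j}$, for $0\le j<i$. This gives
\[
\|u\|_{S([1,\Gamma^i])}\lesssim16^{i/6},\qquad\cE_1(V_i(-1))\le\eta .
\]
The second bound implies $\|V_i(-1)\|_{\dot H^{1/2}}^2\lesssim\eta$. By Theorem \ref{str} and (\ref{pc}), $\|e^{i(t-1)\Delta}u_i(1)\|_{S([1,\infty))}\lesssim\eta^{1/2}+\epsilon$. Then (\ref{kato}) and a continuity argument give $\|u\|_{S([\Gamma^i,\infty))}=\|u_i\|_{S([1,\infty))}\le1$. \eop

\noindent\emph{Proof of Theorem \ref{main}:} Radial Schwartz functions are dense in the radial subspace of $\dot H^{1/2}$. So Theorems \ref{quant} and \ref{local} show that every radial solution is global, has finite $S(\R)$ norm, and scatters.

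For (\ref{uniform}) it suffices to bound the $S$ norms of solutions $u^{(n)}$ whose radial data $\phi_n$ are bounded in $\dot H^{1/2}$. We use the linear profile decomposition (\cite{K}; see \cite{S}, \cite{Y} for this regularity). Along a subsequence,
\[
\phi_n=\sum_{j\le J}(\lambda_n^j)^{1/2}\big[e^{it_n^j\Delta}\phi^j\big](\lambda_n^jx)+r_n^J,\qquad
\lim_{J\to\infty}\limsup_{n\to\infty}\|e^{it\Delta}r_n^J\|_{S(\R)}=0 .
\]
The $\phi^j$ are radial, $\sum\|\phi^j\|^2_{\dot H^{1/2}}<\infty$, each $t^j_n$ is zero or tends to $\pm\infty$, and
\[
|\log(\lambda^j_n/\lambda^k_n)|+|t^j_n-(\lambda_n^j/\lambda_n^k)^2t^k_n|\to\infty\qquad(j\ne k).
\]
Let $w^j$ be the solution which agrees asymptotically with $e^{it\Delta}\phi^j$ at $t=\lim t^j_n$. By the first paragraph and the small data theory, $B^{12}=\sum\|w^j\|_{S(\R)}^{12}<\infty$. Put
\[
w^j_n=(\lambda^j_n)^{1/2}w^j\big((\lambda^j_n)^2t+t^j_n,\lambda^j_nx\big),\qquad\tilde u=\sum_{j\le J}w^j_n .
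\]
For $j\ne k$, the product $\|w^j_n(t)\|_6\|w^k_n(t)\|_6$ tends to zero in $L^6(\R)$. Hence $\limsup_n\|\tilde u\|_S\le B$, and $F(\tilde u)-\sum F(w^j_n)\to0$ in $L^{12/5}_tL^{6/5}_x$. By (\ref{kato}), the difference $d=u^{(n)}-\tilde u$ obeys
\[
\|d\|_{S([0,t])}\lesssim o(1)+\big\|(|\tilde u|^4+|d|^4)d\big\|_{L^{12/5}([0,t];L^{6/5})}
\]
as $n\to\infty$ and then $J\to\infty$. Divide $[0,\infty)$ into $C(B)$ intervals on which $\tilde u$ is small in $S$. Induction on these intervals gives $\|d\|_{S([0,\infty))}\le1$ for a large $J$ and all large $n$. Negative times are treated in the same way. \eop

\section{Induction on frequency and the long time estimate}
\begin{theorem}\label{long}
There are absolute constants $\delta>0$ and $C$ such that the following holds. Let $T\ge3$, and let $Z\in C(\R;H^1)$ be a radial solution of
\[
\cL Z=F(Z)+G,\qquad G=G_0+G_1,\qquad G_1=1_JF'(Z)Y .
\]
Assume that $Y$ is as in (\ref{Ybound}), that $G_0\in L^1_tL^2_x$, and that for all $t$
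\[
\|\nabla Z(t)\|_2+\|Z(t)\|_6\le\delta,\qquad\|Z(t)\|_{H^1}\le Te^{-|t|/T},\qquad\|G_0\|_{\cN}\le\delta .
\]
Then for $K\ge C(\log T)^{50/51}$ and every interval $J'$,
\begin{equation}\label{emit}
\Big\|\int_{J'}e^{-is\Delta}P_KF(Z(s))\,ds\Big\|_2\lesssim K^{-17/10}.
\end{equation}
\end{theorem}

Implicit constants in this section do not depend on $\delta$ or $T$. Note that $Z=\cR(F(Z)+G)$. Fix $\phi\in C_0^\infty(-1,1)$ with $\sum_{n\in\mathbf Z}\phi(\omega-n)=1$. Put $\pi_n=\phi(D_t-n)$ and $b=(\pi_{-1}+\pi_0+\pi_1)Z$.

\begin{lemma}\label{prelim}
For $\Omega\ge1$, $|n|\ge2$, and all $R$,
\begin{align}
\||Z|^4\|_{\cP}+\||b|^4\|_{\cP}+\||\Pi_{\le\Omega}Z|^4\|_{\cP}&\lesssim\delta^4,\label{p1}\\
\|\Pi_{>\Omega}\cR G\|_X&\lesssim\Omega^{-3/5},\label{p2}\\
\|\pi_nZ\|_{R,R}&\lesssim\delta.\label{p3}
\end{align}
\end{lemma}

\pf By (\ref{rad2}) and (\ref{s0}), $\|F(Z)\|_{L^\infty_tL^2_x}+\|G\|_{L^2_{t,x}}\lesssim\delta$. Split $Z$ at frequency $|s|^{-1/2}$ and use the equation for the low part. This gives
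\begin{equation}\label{holder}
\|Z(t+s)-Z(t)\|_2\lesssim\delta(|s|^{1/2}+|s|).
\end{equation}

\emph{Proof of (\ref{p1}).} On $A_1$ use (\ref{rad2}). For $R\ge2$ let $\kappa=R^{-3/8}$ and $Z^\kappa=P_{\le\kappa}Z$. By (\ref{rad}), $|Z-Z^\kappa|^2\lesssim\delta^2(\kappa r)^{-1}$, so this part contributes $\delta^4R^{-1/4}$ to $\int_{A_R}\sup_I|Z|^4dr$. By Bernstein's inequality, with $F(Z)\in L^{6/5}_x$,
\[
\|\partial_tZ^\kappa\|_2\lesssim\delta\kappa^{2/3}+\|G(t)\|_2 .
\]
So for $t_0\in I\in\mathcal I_R$,
\begin{align*}
\int_{A_R}\sup_I|Z^\kappa|^4dr&\lesssim\frac1R\Big(\|Z^\kappa(t_0)\|_{L^4(A_R)}^4+\int_I\|Z^\kappa\|_6^3\|\partial_tZ^\kappa\|_2\,dt\Big)\\
&\lesssim\delta^4(R^{-1/3}+\kappa^{2/3}+R^{-1/2})\lesssim\delta^4R^{-1/4}.
\end{align*}
The functions $b$ and $\Pi_{\le\Omega}Z$ are averages of time translates of $Z$, so they obey the same bound.

\emph{Proof of (\ref{p2}).} For $G_0$ use (\ref{force}). By (\ref{pot}), (\ref{Ybound}) and (\ref{p1}), $\|G_1\|_{X^*}\lesssim\delta^4$. With Lemma \ref{res} this settles $\Omega\le20$. For larger $\Omega$, let the subscripts $\le$ and $>$ denote $\Pi_{\le\Omega/20}$ and $\Pi_{>\Omega/20}$, and let $\mathbf Y=1_JY$. Then $\Pi_{>\Omega/2}$ annihilates $F'(Z_\le)\mathbf Y_\le$, and
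\[
|G_1-F'(Z_\le)\mathbf Y_\le|\lesssim|Z|^4|\mathbf Y_>|+(|Z|+|Z_\le|)^3|Z_>||\mathbf Y_\le| .
\]
By (\ref{holder}) and (\ref{rad}), $|Z_>|\lesssim\Omega^{-1/4}r^{-1/2}$. By (\ref{rad2}), the coefficient of $|\mathbf Y_\le|$ therefore has $\cP$ norm $O(\Omega^{-1/4})$. So $\|\Pi_{>\Omega/2}G_1\|_{X^*}\lesssim\Omega^{-1/4}$ by (\ref{pot}) and (\ref{Ybound}). Lemma \ref{res} supplies the further factor $\Omega^{-7/20}$.

\emph{Proof of (\ref{p3}).} For $R\le4$ use (\ref{rad2}). Otherwise let $\chi$ be a smooth cutoff at scale $R$, equal to $1$ on $A_R$ and supported in $R/2\le r<4R$. Let $\tilde\pi_n$ be a fattened version of $\pi_n$ whose symbol vanishes at $\omega=0$. Then
\[
\pi_n\chi Z=\pi_n\cR\big(\chi\tilde\pi_nF(Z)+[\Delta,\chi]Z+\chi G_0+\chi G_1\big).
\]
The kernel of $\tilde\pi_n$ has mean zero, and $|Z|^4\lesssim\delta^4/R$ on the support of $\chi$. So (\ref{holder}) bounds the first term by $O(\delta/R)$ in $L^\infty_tL^2_x$. The commutator obeys the same bound, because $\|Z\|_{L^2(r\sim R)}\lesssim R^{2/3}\|Z\|_6$. Both terms thus have $\|\cdot\|^*_{R',R}\lesssim\delta$ for $R'\sim R$, and Lemma \ref{res} applies. Finally, $\|\chi G_0\|_{\cN}\lesssim\delta$ by the same use of $L^6$, and $\|\chi G_1\|_{X^*}\lesssim\delta^4$. \eop

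We now approximate $Z$ by a function which is Gevrey regular in time. Put
\[
\theta=0.43,\qquad\sigma_n=\exp\big(-\max(|n|-20,0)^{0.51}\big).
\]

\begin{definition}[Approximant]
An approximant is a sum $z=\sum_{|n|\ge2}z_n$ with the following properties. Each $z_n$ has time frequencies in $[n-1,n+1]$ and equals $\pi_nZ$ on every shell $A_R$ with $R\ge\sigma_n^{-2}$. Moreover,
\begin{equation}\label{gev}
\|z_n\|_{R,\ell}\le C_0\delta\,(\sigma_n\ell^{1/2}+\sigma_n^\theta)\qquad\text{for all }R\le\ell<\infty .
\end{equation}
\end{definition}

By (\ref{p3}), $\|\pi_nZ\|_{R,\ell}\lesssim\delta(\ell/R)^{1/2}$. We fix the absolute constant $C_0$ so that (\ref{gev}) holds automatically when $R\ge\sigma_n^{-2}$. For $|n|\le20$ this covers every shell.

\begin{lemma}\label{approx}
There is an approximant $z$ with $\|Z-b-z\|_X\lesssim1$.
\end{lemma}

\pf Let $z$ be an approximant for which $y=Z-b-z$ lies in $X$. One example is obtained by taking $z_n=0$ on the shells $R<\sigma_n^{-2}$. Define
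\[
z_n'=\pi_n\cR F(b+z)\ \text{ on the shells }R<\sigma_n^{-2},\qquad z'_n=\pi_nZ\ \text{ on the others}.
\]
We will show that $z'$ is an approximant, and that $y'=Z-b-z'$ obeys $\|y'\|_X\le C+\frac12\|y\|_X$. The lemma then follows by iterating finitely many times.

\emph{Step 1. Pointwise bounds.} Use (\ref{gev}) if $\sigma_nR^{1/2}<1$, and (\ref{p3}) otherwise. This gives
\begin{equation}\label{diag}
\|z_n\|_{R,R}\lesssim\delta(\sigma_nR^{1/2})^\vartheta,\qquad0\le\vartheta\le\theta .
\end{equation}
Since the time frequencies of $z_n$ lie in an interval of length two, $|z_n|\lesssim\varpi^{-1}\|z_n\|_{R,R}$ on $A_R$. Write $z_0=b$. For $I\in\mathcal I_R$ and $\vartheta\in\{\frac38,\theta\}$ we obtain
\begin{equation}\label{sup}
\Big(\int_{A_R}\sup_I|z_n|^4dr\Big)^{1/4}\lesssim\delta\,\sigma_n^\vartheta R^{\vartheta/2-1/4}.
\end{equation}
For $n=0$ this follows from (\ref{p1}). Summing (\ref{sup}) with $\vartheta=\frac38$ gives $\||b+z|^4\|_{\cP}\lesssim\delta^4$.

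\emph{Step 2. The remainder.} On $A_R$,
\[
y'=m_R(D_t)\cR\big(F(Z)-F(b+z)+G\big),\qquad m_R(\omega)=\sum_{n:\ \sigma_n^{-2}>R}\phi(\omega-n).
\]
The symbol $m_R$ has size $1$ at scale $1$ and is supported in $|\omega|\ge20$. Also $|F(Z)-F(b+z)|\lesssim(|Z|^4+|b+z|^4)|y|$. By Lemma \ref{res}, (\ref{pot}), (\ref{p1}) and (\ref{p2}), $\|y'\|_X\lesssim1+\delta^4\|y\|_X$.

\emph{Step 3. The bound (\ref{gev}) for $z'$.} Let $|n|>20$. Expand $F(b+z)$ into monomials $z_{n_1}\cdots z_{n_5}$ with $|n_1|\ge\dots\ge|n_5|$. A monomial contributes to $z'_n$ only if $|n\pm n_1\pm\dots\pm n_5|\le11$. In particular $n_1\ne0$, and $n,n_2,\dots,n_5$ determine $n_1$ up to $O(1)$ choices. For $x_1\ge\dots\ge x_5\ge0$ and $0<\gamma<1$, concavity gives
\[
(x_1+\dots+x_5)^\gamma\le x_1^\gamma+\sum_{j=2}^5\big(j^\gamma-(j-1)^\gamma\big)x_j^\gamma .
\]
When $\gamma=0.51$, the coefficient is less than $0.425$ for $j=2$ and less than $\frac13$ for $j\ge3$. So $\sigma_{n_1}\sigma_{n_2}^{0.425}(\sigma_{n_3}\sigma_{n_4}\sigma_{n_5})^{1/3}\lesssim\sigma_n$. This inequality and its $\theta$-th power imply
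\begin{equation}\label{weights}
(\sigma_{n_1}\ell^{1/2}+\sigma_{n_1}^\theta)\,\sigma_{n_2}^\theta(\sigma_{n_3}\sigma_{n_4}\sigma_{n_5})^{3/8}\lesssim(\sigma_n\ell^{1/2}+\sigma_n^\theta)(\sigma_{n_2}\cdots\sigma_{n_5})^{1/200}.
\end{equation}
By (\ref{sup}) and H\"older's inequality in $r$,
\[
\|z_{n_1}\cdots z_{n_5}\|^*_{R',\ell}\lesssim\delta^4\sigma_{n_2}^\theta(\sigma_{n_3}\sigma_{n_4}\sigma_{n_5})^{3/8}R'^{\,\theta/2-7/16}\|z_{n_1}\|_{R',\ell}.
\]
By (\ref{gev}) when $R'\le\ell$, and by (\ref{diag}) when $R'>\ell$,
\[
\|z_{n_1}\|_{R',\ell}\lesssim\delta R'^{\,\theta/2}(\sigma_{n_1}\ell^{1/2}+\sigma_{n_1}^\theta).
\]
Since $\theta<\frac7{16}$, the sum over $R'$ converges. By (\ref{weights}), so does the sum over the indices. Lemma \ref{res} now gives
\[
\|\pi_n\cR F(b+z)\|_{R,\ell}\lesssim\delta^5(\sigma_n\ell^{1/2}+\sigma_n^\theta).
\]
This implies (\ref{gev}) when $\delta$ is small. \eop

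\noindent\emph{Proof of Theorem \ref{long}:} Let
\[
e(\Omega)=\sum_RR^{-1/4}\|\Pi_{>\Omega}Z\|_{R,\infty}.
\]
We first show that $e(\Omega)\lesssim1$ for $\Omega\ge\Omega_0=C'(\log T)^{100/51}$, with $C'$ a large constant. Take a dyadic $\ell\sim T^8$. Since $\|Z\|_X\lesssim T^{3/2}$, the shells $R>\ell$ contribute $O(1)$. The times $|t|>\ell$ contribute $O(1)$ by the exponential decay of $Z$ and the rapid decay of the kernel of $\Pi_{\le\Omega}$. In the remaining region we use $\Pi_{>\Omega}b=0$, Lemma \ref{approx} and (\ref{gev}), and obtain the bound
\[
C+C\sum_{|n|\ge\Omega-1}(\sigma_n\ell^{1/2}+\sigma_n^\theta)\lesssim1 .
\]

Next, $\Pi_{>\Omega}F(\Pi_{\le\Omega/10}Z)=0$. So by (\ref{pot}) and (\ref{p1}),
\begin{equation}\label{Fhigh}
\|\Pi_{>\Omega}F(Z)\|_{X^*}\lesssim e(\Omega/10).
\end{equation}
With Lemma \ref{res} and (\ref{p2}) this gives $e(\Omega)\lesssim\Omega^{-7/20}e(\Omega/20)+\Omega^{-3/5}$. Two iterations show that $e(\Omega)\lesssim\Omega^{-3/5}$ for $\Omega\ge400\,\Omega_0$.

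Finally take $\Omega=K^2/100$. By (\ref{dual}) and (\ref{Fhigh}), $\Pi_{>\Omega}F(Z)$ contributes $K^{-1/2}K^{-6/5}$ to (\ref{emit}). The rest can be written as
\[
P_K\Pi_{\le\Omega}F(Z)=\cL H,\qquad H=\sum_{j\ge0}(-i\partial_t)^j\Delta^{-j-1}P_K\Pi_{\le\Omega}F(Z).
\]
By Bernstein's inequality in $t$ the series converges, and $\|H\|_{L^\infty_tL^2_x}\lesssim K^{-2}$. This part contributes only the boundary values of $ie^{-is\Delta}H(s)$. \eop

\section{Estimates away from the origin}
We now begin the proof of Theorem \ref{step}. From here on,
\[
-1\le\tau\le-1/\Gamma,\qquad R=h^{1/4},\qquad R_0=R/(8\Gamma),\qquad\beta=1/100 .
\]

\subsection{Splitting the free wave}
\begin{lemma}\label{split}
We have $W=\Wn+\Wf$, where $\Wf$ is a radial Schwartz function that vanishes for $r\le R_0$, and
\begin{gather}
|\Wf|+r^{-1}|\nabla\Wf|\lesssim_\Gamma\epsilon r^{-1/2+\beta},\qquad|\cL\Wf|+|\nabla\cL\Wf|\lesssim_\Gamma\epsilon R^{-10}1_{r\le R},\label{far}\\
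\|m_h(D)\Wn\|_2^2+h^{3/4}\|\Wn\|_2^2\lesssim_\Gamma\epsilon h,\qquad\|\Wn\|_4\lesssim_\Gamma\epsilon.\label{near}
\end{gather}
\end{lemma}

\pf Constants may depend on $\Gamma$. Let $g_\rho=\psi(16\Gamma x/\rho)W_0$ and $\tilde W=\sum_{\rho>R}e^{i\tau\Delta}P_\rho g_\rho$. By (\ref{bessel}) and Cauchy--Schwarz,
\[
|e^{i\tau\Delta}g_\rho(r)|\lesssim\epsilon\Big(\int_0^\rho\min\big(1,(rr')^{-1}\big)dr'\Big)^{1/2}\lesssim\epsilon r^{-1/2}\log^{1/2}(2+r\rho).
\]
Convolving with the kernel of $P_\rho$, we find
\[
|\nabla^je^{i\tau\Delta}P_\rho g_\rho|\lesssim\epsilon\rho^{j-1/2+\beta}\qquad\text{when }\rho/(4\Gamma)\le r\le10\rho .
\]
Now $g_\rho$ is supported in $r\le\rho/(8\Gamma)$, and $\|g_\rho\|_1\lesssim\epsilon\rho^{1/2}$. The phase in the kernel of $e^{i\tau\Delta}P_\rho$ is stationary only at distances between $\rho/\Gamma$ and $4\rho$. So for all other $r$, the same derivatives are $O(\epsilon(\rho+r)^{-100})$.

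Put $\Wf=(1-\psi(x/R_0))\tilde W$. Summing in $\rho$ gives (\ref{far}), and shows that $\|\tilde W-\Wf\|_{H^1}\lesssim\epsilon R^{-10}$. It remains to prove (\ref{near}) for
\[
W-\tilde W=P_{\le R}W+\sum_{\rho>R}e^{i\tau\Delta}P_\rho(W_0-g_\rho).
\]
Hardy's inequality for $f$ gives $\|P_{\le R}W\|_2^2\lesssim\epsilon^2R$, and hence $\|\nabla P_{\le R}W\|_2^2\lesssim\epsilon^2R^3$. By (\ref{pc}), $\|P_{\le R}W\|_4\lesssim\|e^{it\Delta}f\|_4\lesssim\epsilon$.

The term of index $\rho$ has $L^2$ norm $\rho^{-1/2}\alpha_\rho(f)$. By Lemma \ref{sum}, the sum of these terms is $O(\epsilon)$ in $H^{1/2}\subset L^4$. Its contribution to $\|m_h(D)\cdot\|_2^2$ is $O(N\Xi(f,N)+h\epsilon^2)=O(\epsilon h)$. \eop

\subsection{The bootstrap hypothesis}
Let $U^\sharp=U-\Wf=V+\Wn$. Then
\[
\cL U^\sharp=cF(U^\sharp)+\Gf,\qquad\Gf=c\big[F(U^\sharp+\Wf)-F(U^\sharp)\big]-\cL\Wf .
\]
Write $U^\sharp=Z+Y$, where $Y$ solves
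\begin{equation}\label{Yeq}
\cL Y=cP_{>N}Q,\qquad Y(-1)=P_{>N}U^\sharp(-1),\qquad Q=F(Z+Y)-F(Z)-F'(Z)Y .
\end{equation}
Since $U^\sharp$ is a given Schwartz function, (\ref{Yeq}) is a semilinear equation for $Y$. It has an $H^2$ solution as long as $\|Y\|_{L^4_\tau L^\infty_x}$ stays finite, and $\hat Y$ is supported in $|\xi|\ge N$. The low part solves
\begin{equation}\label{Zeq}
\cL Z=cF(Z)+cF'(Z)Y+H,\qquad H=cP_{\le N}Q+\Gf .
\end{equation}
Define
\[
\Phi(\tau)=\|\nabla Z\|_2^2+\frac c3\|Z\|_6^6+N^2\|Y\|^2_{\cD^0([-1,\tau])}+h\|Y\|^2_{\cD^{1/2}([-1,\tau])}+h^{3/4}\|U^\sharp\|_2^2 .
\]
By the hypothesis of Theorem \ref{step}, (\ref{near}) and (\ref{rad}), we have $\Phi(-1)\le C_1\eta h$. The constant $C_1$ is absolute; in particular it does not depend on $\Gamma$. We assume that
\begin{equation}\label{boot}
\Phi\le2C_1\eta h\quad\text{on }J=[-1,\tau_1],
\end{equation}
and will show that then $\Phi\le\frac32C_1\eta h$ on $J$. By continuity, (\ref{boot}) will hold with $\tau_1=-1/\Gamma$. All spacetime norms below are taken over $J$.

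\subsection{An exterior Strichartz estimate}
In this subsection, constants implied by $\lesssim$ may depend on $\Gamma$ and $\eta$, but not on $\epsilon$, $\Lambda$ or $h$.

\begin{lemma}\label{ext}
Let $a(\tau)=1+\|r^{1/2}U^\sharp(\tau)\|_{L^\infty(r\ge R_0)}$. Then
\[
\|a\|_{L^4}^4+\|a\|_{L^6}^3\lesssim h^{5/8}\log^2h .
\]
\end{lemma}

\pf Let $M=2C_1\eta R$, so that $\|U^\sharp\|_2^2\le M$. By (\ref{rad}), (\ref{s0}), (\ref{s2}) and (\ref{boot}),
\begin{equation}\label{crude}
\|r^{1/2}Z\|^2_{L^\infty_{\tau,x}}\lesssim h^{5/8},\qquad\|r^{1/2}Y\|_{L^4_\tau L^\infty_x\cap L^6_\tau L^\infty_x}\lesssim1 .
\end{equation}
Put $j_*=2\log_2h$ and $r_j=\frac12R_0(1+j/j_*)$, and let
\[
\Theta_j=\int_J\|r^{1/2}U^\sharp\|^4_{L^\infty(r\ge r_j)}d\tau .
\]
Then $\Theta_0\lesssim h^{5/4}$. Let $\chi_j$ increase smoothly from $0$ at $r_{j-1}$ to $1$ at $r_j$. We estimate $\cL(\chi_jU^\sharp)$ in $L^1_\tau L^2_x$. First,
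\[
\|\chi_jF(U^\sharp)\|_{L^1_\tau L^2_x}\le4R_0^{-2}\Theta_{j-1}M^{1/2}.
\]
Next, $\|[\Delta,\chi_j]U^\sharp\|_{L^1_\tau L^2_x}\lesssim h^{1/4}\log^2h$. Here we use $\|\nabla Z\|_2\lesssim h^{1/2}$, and the last bound in (\ref{s1}) for $\nabla Y$. The terms $|\Wf|^5$ and $\cL\Wf$ contribute $O(1)$ by (\ref{far}).

Divide $J$ into at most $1+M^{-1/2}\|\cL(\chi_jU^\sharp)\|_{L^1_\tau L^2_x}$ intervals, on each of which this forcing has norm at most $M^{1/2}$. By (\ref{s0}), each interval contributes at most $CM^2$ to $\Theta_j$. Hence
\[
\Theta_j\le C(M/R_0)^2\,\Theta_{j-1}+O(h^{5/8}\log^2h),
\]
with $C$ absolute. Since $M/R_0=16C_1\Gamma\eta$, the coefficient is at most $\frac12$. Iterating $j_*$ times gives the $L^4$ bound. The $L^6$ bound follows by interpolation with (\ref{crude}). \eop

\begin{lemma}\label{farforce}
We have
\[
h^{-1/8}\|\Gf\|_{L^1_\tau L^2_x}+h^{-1/2}\|\nabla\Gf\|_{L^1_\tau L^2_x}+h^{-1/6}\|\Gf\|_{L^1_\tau L^6_x}+h^{-1/2}\|\Gf\|_{L^2_{\tau,x}}\lesssim\epsilon .
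\]
\end{lemma}

\pf The term $\cL\Wf$ is acceptable by (\ref{far}). The rest, which we call $G$, is supported in $r\ge R_0$ and obeys
\begin{align*}
|G|&\lesssim\epsilon r^{-2+\beta}a^3|U^\sharp|+\epsilon r^{-5/2+5\beta}\lesssim\epsilon r^{-5/2+5\beta}a^4,\\
|\nabla G|&\lesssim\epsilon r^{-2+4\beta}a^3(|\nabla Z|+|\nabla Y|)+\epsilon r^{-1+\beta}a^3|U^\sharp|+\epsilon r^{-3/2+5\beta}.
\end{align*}
By Lemma \ref{ext}, up to powers of $\log h$ we have $\|a^3\|_{L^1}\lesssim h^{15/32}$ and $\|a^3\|_{L^2}+\|a^4\|_{L^1}\lesssim h^{5/8}$. In particular,
\[
R^{-2+4\beta}\|a^3\|_{L^1}\lesssim1,\qquad\text{because }\tfrac{15}{32}+\beta<\tfrac12 .
\]
Since $\|U^\sharp\|_2\lesssim h^{1/8}$ and $\|\nabla Z\|_2\lesssim h^{1/2}$, this gives the $L^1_\tau L^2_x$ bounds for $G$ and for the $\nabla Z$ term.

The other bounds hold with a power to spare. By (\ref{s1}), the $\nabla Y$ term is at most
\[
\epsilon R^{-3/2+4\beta}\|a^3\|_{L^2}\lesssim\epsilon h^{1/4+2\beta}.
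\]
The next term is $O(\epsilon h^{11/32+2\beta})$, and the last one is $O(\epsilon)$. Finally, $\|G\|_{L^1_\tau L^6_x}\lesssim\epsilon h^{1/12+2\beta}$ and $\|G\|_{L^2_{\tau,x}}\lesssim\epsilon h^{1/4+2\beta}$. \eop

Since $\frac d{d\tau}\|U^\sharp\|_2\le\|\Gf\|_2$, the last term of $\Phi$ increases by at most $O(\epsilon h)$ on $J$.

\section{Energy increment}
We rescale $Z$ and $Y$ by (\ref{scale}) with $\lambda=1/h$, and keep the same names. After a time translation, $J\subset[0,h^2]$. The frequency $N$ becomes $\Lambda$. The coefficient satisfies $\Gamma^{-2}\le c\le1$, $c'\le0$ and $|c'|\lesssim h^{-2}$. Constants may now depend on $\Gamma$, but not on $\eta$.

In these units (\ref{boot}) and Lemma \ref{farforce} give
\begin{gather*}
\|\nabla Z\|_2+\|Z\|_6\lesssim\eta^{1/6},\qquad\|Z\|_2\lesssim\eta^{1/2}h^{5/8},\\
\Lambda\|Y\|_{\cD^0}+\|Y\|_{\cD^{1/2}}\lesssim\eta^{1/2},\qquad\|\Gf\|_{\cN}\le C(\eta)\epsilon .
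\end{gather*}
We take $\epsilon$ and $\Lambda_0^{-1}$ so small that $C(\eta)\epsilon+\Lambda^{-2/5}\le\eta^{5/2}$.

\begin{lemma}\label{quad}
We have
\[
\Lambda\|Q\|_{L^1_tL^2_x}+\|Q\|_{L^1_t\dot H^{1/2}_x}+\|H\|_{L^1_t(\dot H^1\cap L^6)}\lesssim\eta^{5/2},\qquad\|H\|_{L^2_{t,x}}\lesssim\eta .
\]
\end{lemma}

\pf Each monomial in $Q$ contains at least two factors $Y$, so $|Q|\lesssim|Y|^2|Z|^3+|Y|^5$. By Theorem \ref{str},
\[
\|Q\|_{L^1_tL^2_x}\lesssim\|Y\|^2_{L^2_tL^\infty_x}+\|Y\|^4_{L^4_tL^\infty_x}\|Y\|_{L^\infty_tL^2_x}\lesssim\Lambda^{-2}+\eta^{5/2}\Lambda^{-1}.
\]
Next take differences in $x$ and use (\ref{besov}), (\ref{rad2}) and $\dot H^1\subset\dot B^{1/2}_{4,2}$. This gives
\begin{align*}
\|Q\|_{L^1_t\dot H^{1/2}}\lesssim{}&\|Y\|_{L^2_t\dot B^{1/2}_{\infty,2}}\|Y\|_{L^2_tL^\infty_x}\|Z\|^3_{L^\infty_tL^6_x}+\|Y\|_{L^\infty_t\dot H^{1/2}}\|Y\|^4_{L^4_tL^\infty_x}\\
&+\|Z\|_{L^\infty_t\dot B^{1/2}_{4,2}}\big(\|Y\|^2_{L^2_tL^\infty_x}\|Z\|^2_{L^\infty_tL^8_x}+\|Y\|^4_{L^4_tL^{16}_x}\big).
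\end{align*}
Since $\|Y\|_{L^4_tL^{16}_x}\lesssim\|Y\|_{\cD^{3/8}}\lesssim\Lambda^{-1/4}$, the right side is $O(\Lambda^{-1}+\eta^{5/2})$.

The $L^1_t$ bound for $H$ follows from Bernstein's inequality. Finally, Bernstein's inequality from $L^1$ to $L^2$ gives
\[
\|P_{\le\Lambda}Q\|_{L^2_{t,x}}\lesssim\|Y\|^2_{L^4_tL^\infty_x}+\Lambda\|Y\|^5_{L^{10}_tL^5_x}\lesssim\eta+\Lambda\|Y\|_{\cD^0}\|Y\|_{\cD^{1/2}}^4\lesssim\eta .\quad\Box
\]

By (\ref{Yeq}) and Lemma \ref{quad}, the two terms of $\Phi/h$ that involve $Y$ increase by at most $O(\eta^3)$. It remains to control the energy of $Z$.

\begin{lemma}\label{apply}
Let $\tilde Z=c^{1/4}Z$. Then (\ref{emit}) holds for $\tilde Z$, for all $K\ge\Lambda$ and all $J'\subset J$.
\end{lemma}

\pf On $J$, equation (\ref{Zeq}) gives
\[
\cL\tilde Z=F(\tilde Z)+F'(\tilde Z)(c^{1/4}Y)+G_0,\qquad G_0=c^{1/4}H+\frac{ic'}{4c}\tilde Z .
\]
Extend $\tilde Z$ to the right of $J$ by solving $\cL\tilde Z=F(\tilde Z)-ih^{-2}\tilde Z$. Extend it to the left by solving the same equation with the opposite sign in the last term. These $H^1$ solutions are global. Their mass and energy decay at least like $e^{-2\,\mathrm{dist}(t,J)/h^2}$.

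Include the damping terms in $G_0$. They are $O(\eta^{1/6})$ in $L^1_t(\dot H^1\cap L^6)$, and $O(h^{-1}\eta^{1/2}h^{5/8})$ in $L^2_{t,x}$. The same is true of $c'\tilde Z/c$ on $J$. By Lemma \ref{quad}, $\|G_0\|_{\cN}\lesssim\eta^{1/6}$. Also $\|c^{1/4}Y\|_{\cD^{1/2}}\lesssim\eta^{1/2}$.

So for small $\eta$, Theorem \ref{long} applies with $T\sim h^2$. Since $h\le16^{2\Lambda}$, we have $\log T\lesssim\Lambda$. Therefore $C(\log T)^{50/51}\le\Lambda$ when $\Lambda_0$ is large. \eop

\begin{lemma}\label{energy}
The energy $E=\frac12\|\nabla Z\|_2^2+\frac c6\|Z\|_6^6$ increases by at most $O(\eta^{5/2})$ on $J$.
\end{lemma}

\pf Let $\langle\cdot,\cdot\rangle$ be the real $L^2$ inner product, for which $F'(Z)$ is symmetric. By (\ref{Zeq}) and $c'\le0$,
\[
\frac{dE}{dt}\le-\langle H,\partial_tZ\rangle-c\langle F'(Z)Y,\partial_tZ\rangle=-\langle H,\partial_tZ\rangle-c\langle Y,\partial_tF(Z)\rangle .
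\]
Substitute (\ref{Zeq}) in the first term and use $\langle H,iH\rangle=0$. Its time integral is then bounded by
\[
\|H\|_{L^1_t\dot H^1}\|\nabla Z\|_{L^\infty_tL^2_x}+\|H\|_{L^1_tL^6_x}\|Z\|^5_{L^\infty_tL^6_x}+\|H\|_{L^2_{t,x}}\|Z\|^4_{L^\infty_tL^8_x}\|Y\|_{L^2_tL^\infty_x}.
\]
This is $O(\eta^{5/2})$ by Lemma \ref{quad}.

In the second term, integrate by parts in time and use $\partial_tY=i\Delta Y-icP_{>\Lambda}Q$. Since $\|F(Z)\|_2\lesssim1$, the boundary terms and the terms containing $c'$ or $Q$ are $O(\Lambda^{-1})$. What remains is
\[
\sum_{K\ge\Lambda}\int\big\langle i\Delta(c^{-1/4}Y),P_KF(\tilde Z)\big\rangle\,dt .
\]
Write $c^{-1/4}Y$ as a superposition of truncated free waves, as in \S2.2. Lemma \ref{apply} bounds the sum by
\[
\sum_{K\ge\Lambda}K^2\min(\Lambda^{-1},K^{-1/2})K^{-17/10}\lesssim\Lambda^{-2/5}\le\eta^{5/2}.\quad\Box
\]

\noindent\emph{Proof of Theorem \ref{step}:} Return to the units of \S5. We have shown that $\Phi$ increases by at most $C(\Gamma)\eta^{5/2}h$ on $J$. For small $\eta$ this closes the bootstrap, so (\ref{boot}) holds on $[-1,-1/\Gamma]$. Since $U=Z+Y+\Wf$, Theorem \ref{str} and (\ref{far}) give $\|u\|_{S([1,\Gamma])}\lesssim_\Gamma h^{1/6}$.

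At $\tau=-1/\Gamma$ we have $V=Z+Y-\Wn$ and $c=\Gamma^{-2}$. Let $N'=\Gamma^{1/2}N/16$. By (\ref{rad}), (\ref{boot}) and (\ref{near}),
\[
\|P_{\le N'}Y\|_6^6\lesssim\|Y\|_4^4\,N'^2\|Y\|_2^2\lesssim\Gamma\eta^3h,\qquad\|P_{\le N'}\Wn\|_6^6\lesssim_\Gamma\epsilon h .
\]
Together with (\ref{boot}) and (\ref{near}), this gives
\[
\|m_h(D)V\|_2^2+\Gamma^{-2}\|P_{\le N'}V\|_6^6+h^{3/4}\|V\|_2^2\le C_2\eta h,
\]
where $C_2$ does not depend on $\Gamma$.

The rescaling (\ref{resc}) multiplies squared $L^2$ norms by $\Gamma^{-1/2}$, and sixth powers of $L^6$ norms by $\Gamma^{-7/2}$. It divides frequencies by $\Gamma^{1/2}$, so it takes $N'$ to $N/16$. Also $m_{h/16}(\Gamma^{-1/2}\xi)\le m_h(\xi)$. Hence
\[
\cE_{h/16}(V_1(-1))\le\Gamma^{-1/2}C_2\eta h\le\eta h/16,
\]
provided that $\Gamma\ge(16C_2)^2$. This proves Theorem \ref{step}, and with it Theorems \ref{quant} and \ref{main}. \eop

\end{document}
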